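\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\acou}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Commutators close to the identity]{Commutators close to the identity and the\\ optimal form of the Brown--Pearcy theorem}
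\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an absolute factor, how small the product $\|D\|\|X\|$ can be when a given operator on a separable infinite-dimensional Hilbert space is written as a commutator $[D,X]$. In particular, we show (i) that $\|[D,X]-1\|\leq\eps$ can be achieved with $\|D\|\|X\|=O(\log\frac1\eps)$, which settles a question of Popa and improves Tao's bound $O(\log^5\frac1\eps)$ to the optimal order, and (ii) that the constant $\frac12$ in Popa's lower bound $\frac12\log\frac1\eps$ can asymptotically be replaced by $1$. The proofs are elementary and rest on division by differences of coordinate functions.
\end{abstract}

\maketitle

\section*{Introduction}
Our subject is the size of the factors in a commutator of bounded operators on a separable infinite-dimensional Hilbert space $\cH$. For an operator $T$ we write $\gamma(T)$ for the infimum of $\|D\|\|X\|$ over all decompositions $T=[D,X]$, and we call it the \emph{commutator cost} of $T$.

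First, it is classical when the cost is finite. Wintner~\cite{Wi} and Wielandt~\cite{Wie} proved that the identity is not a commutator. Their argument applies in the Calkin algebra, so it also excludes the sum of a non-zero scalar and a compact operator. Brown and Pearcy~\cite{BP} proved that every other operator is a commutator.

Next, one may ask how fast the cost blows up near the excluded operators. Popa~\cite{Pop} showed that $\|[D,X]-1\|\leq\eps$ forces $\|D\|\|X\|\geq\frac12\log\frac1\eps$, and he asked whether this can be significantly improved \cite[Remark~2.9]{Pop}. The construction of Brown and Pearcy only gives examples with $\|D\|\|X\|=O(\eps^{-2})$. Tao~\cite{Ta} found examples with $\|D\|\|X\|=O(\log^5\frac1\eps)$, and Krishna and Johnson~\cite{KJ} carried these over to $C^*$-algebras containing the Cuntz algebra $\cO_2$. The exponent $5$ has reportedly been lowered to $4$ by Bilich. As far as we know, the true order of growth has remained open.

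Related questions have been studied in the presence of a trace. For the cost of trace-zero matrices, and of trace-zero elements of finite von Neumann algebras, see Johnson--Ozawa--Schechtman~\cite{JOS} and Wang~\cite{Wa}. Thom and Wang~\cite{TW} recently showed that the identity is a commutator of unbounded operators affiliated with a type $\mathrm{II}_1$ algebra.

Here we show that the true order of growth in Popa's problem is $\log\frac1\eps$ (Theorem~\ref{thm:identity}). Thus his bound can only be improved by a constant factor, and we do improve it by a factor $2$ asymptotically (Theorem~\ref{thm:lower}). We then compute the cost of every operator. If $\|T\|_\ess$ is the essential norm of $T$, and $\delta(T)$ is its distance to the scalars modulo the compact operators, then, up to absolute factors,
\[
 \gamma(T)\asymp\|T\|+\|T\|_\ess\log\frac{\|T\|_\ess}{\delta(T)}
\]
(Theorem~\ref{thm:general}). This contains the theorem of Brown and Pearcy, which we do not use.

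The method bears some resemblance to Ponge's treatment~\cite{Po} of traces on pseudodifferential operators. A commutator with a coordinate function multiplies a Schwartz kernel by $x-y$. Ponge therefore produces commutators by dividing kernels by $x-y$, and he allows the quotient to be more singular than the original operator. After localization, this reduces any operator to a single model operator. Our proofs also involve division and reduction to a model. In operator theory the two divisions that we need take familiar forms, namely Halmos' use of the shift~\cite{Ha} and Rosenblum's operator equation~\cite{Ro}.

On the circle, dividing the kernel of the identity gives a first order operator, whose Fourier coefficients grow linearly. To keep the quotient bounded we twist the coordinate function by operator weights. The problem then becomes that of passing from an operator $Q$ to $Q+2$ in $O(n)$ steps, each of which is a bounded similarity up to an error exponentially small in $n$. The new point of the paper is that this is possible (Proposition~\ref{prop:translation}).

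Several ingredients of the proof are known. The exponential instability of the spectrum of a Jordan block is standard (see~\cite{TE}), and the relation between nilpotent and normal operators is a theme of Herrero's work~\cite{He}. The use of a diagonal similarity to shrink the corner entry of a matrix also occurs in~\cite{Ta}. There it is combined with a fixed point argument, which we replace by an Eilenberg swindle on spectral multiplicities. The reduction of a general operator to a model uses compressions and triangular similarities in the manner of~\cite{BP} and~\cite{AS}. Our lower bound is a quantitative version of Wintner's spectral argument.

Section~\ref{sec:coordinates} contains the two division lemmas. In Section~\ref{sec:statements} we recall the earlier theorems and state ours. The lower bounds are proved in Section~\ref{sec:lower}, and Popa's problem is solved in Section~\ref{sec:identity}. Sections~\ref{sec:compact} and~\ref{sec:noncompact} deal with compact and non-compact operators, respectively.

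\begin{notation}
Hilbert spaces are complex and separable, operators are bounded, and $\cH$ is always infinite-dimensional. Scalars are identified with multiples of the identity. The sign $\cong$ means unitary equivalence, and $T_L$ is the compression of $T$ to a closed subspace $L$. Unital Banach algebras are complex and satisfy $\|1\|=1$.
\end{notation}

\section{Commutators and coordinate functions}\label{sec:coordinates}
This section gathers the formal properties of the commutator cost.

\begin{definition}
The commutator cost of an element $T$ of a Banach algebra is
\[
 \gamma(T)=\inf\{\|D\|\|X\|;\ T=[D,X]\}\in[0,\infty].
\]
For an operator it is computed in the algebra of all operators on the same space.
\end{definition}

\begin{lemma}\label{lem:formal}
1) We have $\|T\|\leq2\gamma(T)$, and $\gamma(cT)=|c|\gamma(T)$ for $c\in\C\setminus0$.\smallskip

2) If $S$ is invertible, then $\gamma(STS^{-1})\leq\|S\|^2\|S^{-1}\|^2\gamma(T)$.\smallskip

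3) For a countable bounded family of operators, $\gamma(\bigoplus T_k)\leq\sup\gamma(T_k)$.
\end{lemma}
\begin{proof}
The first two parts are immediate. For the third, let $K>\sup\gamma(T_k)$. After rescaling we have $T_k=[D_k,X_k]$ with $\|X_k\|\leq1$ and $\|D_k\|\leq K$, and we take direct sums.
\end{proof}

Let us identify $L^2(S^1,\cH)$ with $\ell^2(\Z,\cH)$, so that the coordinate function $z$ acts as the bilateral shift $A$. If $P$ has kernel $k(z,w)$, then $[A,PA^{-1}]=APA^{-1}-P$ has kernel $(z/w-1)k(z,w)$. For a Fourier multiplier $T=\bigoplus T_k$, division of the kernel by $z/w-1$ thus amounts to solving
\begin{equation}\label{eq:untwisted}
 P_k-P_{k+1}=T_{k+1},\qquad k\in\Z.
\end{equation}
A constant kernel has a quotient which is singular but still bounded. This is the periodic one-dimensional case of \cite[Lemmas~3.1 and~4.1]{Po}. For $T=1$ we get the unbounded solution $P_k=-k$. We shall therefore use a twisted form of~(\ref{eq:untwisted}).

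\begin{lemma}\label{lem:division}
Let $k$ range over $\Z$ or over $\Z/m\Z$. Let $P_k$ be an operator on a Hilbert space $\cH_k$ with $\|P_k\|\leq h$, and let $A_k:\cH_k\to\cH_{k+1}$ be invertible with $\|A_k^{\pm1}\|\leq\beta$. Set
\[
 T_{k+1}=A_kP_kA_k^{-1}-P_{k+1}.
\]
Then $\gamma(\bigoplus T_k)\leq\beta^2h$.
\end{lemma}
\begin{proof}
Let $P=\bigoplus P_k$, and let $A$ be the operator on $\bigoplus\cH_k$ that agrees with $A_k$ on $\cH_k$. Then $\|A^{\pm1}\|\leq\beta$ and $\bigoplus T_k=APA^{-1}-P=[A,PA^{-1}]$.
\end{proof}

The second division concerns a coordinate function with only two values, $2$ and $-2$. It shows that off-diagonal blocks are cheap.

\begin{lemma}[cf.~\cite{Ro}]\label{lem:blocks}
Let $T$ act on $\cH_0\oplus\cH_1$, with diagonal blocks $T_0$ and $T_1$. Then
\[
 \gamma(T)\leq3\max\{\gamma(T_0),\gamma(T_1)\}+\tfrac32\|T\|.
\]
\end{lemma}
\begin{proof}
Let $K>\max\gamma(T_i)$ and write $T_i=[D_i,X_i]$ with $\|X_i\|\leq1$ and $\|D_i\|\leq K$. Set $X=(X_0+2)\oplus(X_1-2)$, and let $D$ have diagonal blocks $D_0,D_1$ and off-diagonal blocks $D_{01},D_{10}$. Then $T=[D,X]$ if and only if
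\[
 -4D_{01}+(D_{01}X_1-X_0D_{01})=T_{01},\qquad 4D_{10}+(D_{10}X_0-X_1D_{10})=T_{10}.
\]
The expressions in parentheses are linear maps of norm $\leq2$. Hence Neumann series give solutions of norm $\leq\frac12\|T\|$. We obtain $\|X\|\leq3$ and $\|D\|\leq K+\frac12\|T\|$.
\end{proof}

\section{The theorems of Brown--Pearcy, Popa and Tao}\label{sec:statements}
For an operator $T$ on $\cH$ let $\|T\|_\ess$ be the norm of its image in the Calkin algebra. For $0<\eps<1$ we set
\[
 \delta(T)=\min_{\lambda\in\C}\|T-\lambda\|_\ess,\qquad
 \Gamma(\eps)=\inf\{\gamma(T);\ \|T-1\|\leq\eps\}.
\]
Note that $\delta(T)\leq\|T\|_\ess\leq\|T\|$. The next two theorems are recalled only for comparison.

\begin{theorem}[\cite{BP}]
An operator $T$ on $\cH$ is a commutator if and only if $T$ is compact or $\delta(T)>0$.
\end{theorem}

\begin{theorem}[\cite{Pop}, \cite{Ta}]
There is $C>0$ such that $\frac12\log\frac1\eps\leq\Gamma(\eps)\leq C\log^5\frac1\eps$ for $0<\eps\leq\frac12$.
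\end{theorem}

Our first result sharpens the lower bound.

\begin{theorem}\label{thm:lower}
Any two elements $D$ and $X$ of a unital Banach algebra satisfy
\[
 \|[D,X]-1\|>e^{-\|D\|\|X\|-1}.
\]
\end{theorem}

The second one answers Popa's question.

\begin{theorem}\label{thm:identity}
For $0<\eps<1$ we have
\[
 \log\tfrac1\eps-1\leq\Gamma(\eps)\leq156\log\tfrac1\eps+560.
\]
Moreover, $\limsup_{\eps\to0}\Gamma(\eps)/\log\frac1\eps\leq108/\log3<100$.
\end{theorem}

We do not determine the best asymptotic constant. To state the last result we set
\[
 \Phi(T)=\|T\|+\|T\|_\ess\log\frac{\|T\|_\ess}{\delta(T)}.
\]
Here $\Phi(T)=\|T\|$ if $T$ is compact, and $\Phi(T)=\infty$ if $\delta(T)=0<\|T\|_\ess$.

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that, for every operator $T$ on $\cH$,
\[
 \tfrac18\Phi(T)\leq\gamma(T)\leq C\,\Phi(T).
\]
\end{theorem}

\section{Lower bounds for the commutator cost}\label{sec:lower}
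Here we prove Theorem~\ref{thm:lower} and the first inequality of Theorem~\ref{thm:general}. Recall that if $w\neq0$ and $XD-w$ is invertible, then so is $DX-w$, with
\begin{equation}\label{eq:jacobson}
 (DX-w)^{-1}=w^{-1}\bigl(D(XD-w)^{-1}X-1\bigr).
\end{equation}

\begin{lemma}\label{lem:halfplane}
Let $D$ and $X$ lie in a unital Banach algebra. Assume that $K=\|D\|\|X\|$ is positive and that $E=[D,X]-1$ has norm $\leq e^{-K-1}$. Then $XD-z$ is invertible whenever $\Re z\geq0$.
\end{lemma}
\begin{proof}
For integers $j\geq0$ set
\[
 \rho_j=\frac1K\sum_{m\geq1}\frac{(K+1)^m}{(j+1)\cdots(j+m)}.
\]
Then we have
\begin{equation}\label{eq:rho}
 \rho_j\leq\frac{e^{K+1}}K,\qquad \rho_{j-1}=\frac{K+1}K\cdot\frac{1+K\rho_j}j\quad(j\geq1).
\end{equation}
Fix $z$ with $\Re z\geq0$. We show by descending induction on $j$ that $XD-z-j$ has an inverse of norm $\leq\rho_j$. If $j\geq K^2+2K$, the Neumann series gives an inverse of norm at most
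\[
 \frac1{j-K}\leq\frac{K+1}{K(j+1)}\leq\rho_j.
\]

Suppose that the claim holds for some $j\geq1$, and set $w=z+j$. As $|w|\geq j$, it follows from~(\ref{eq:jacobson}) and~(\ref{eq:rho}) that $DX-w$ has an inverse of norm at most
\[
 r:=\frac{1+K\rho_j}j=\frac K{K+1}\rho_{j-1}\leq\frac{e^{K+1}}{K+1}.
\]
In particular $r\|E\|\leq\frac1{K+1}$. Therefore $XD-(w-1)=(DX-w)-E$ has an inverse of norm at most $r/(1-r\|E\|)\leq\frac{K+1}Kr=\rho_{j-1}$. This proves the claim, and the case $j=0$ is the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The statement is clear if $D$ or $X$ is zero. Otherwise, suppose that it fails. By Lemma~\ref{lem:halfplane} the spectrum of $XD$ does not meet the half-plane $\Re z\geq0$. Since $[-X,D]=[D,X]$, the lemma also applies to the pair $(-X,D)$. It shows that the spectrum of $DX$ does not meet the half-plane $\Re z\leq0$. The two spectra agree away from $0$, so that of $XD$ is empty. This is impossible.
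\end{proof}

\begin{corollary}\label{cor:lower}
1) Let $t\neq0$ be a commutator in a unital Banach algebra, and set $d=\dist(t,\C)$. Then $d>0$ and $\|t\|\log(\|t\|/d)\leq6\gamma(t)$.\smallskip

2) For every operator $T$ on $\cH$ we have $\Phi(T)\leq8\gamma(T)$.
\end{corollary}
\begin{proof}
Let $t=[D,X]$ and $K=\|D\|\|X\|$, so that $\|t\|\leq2K$. If $d\geq\frac12\|t\|$, then $\|t\|\log(\|t\|/d)\leq2K$. Otherwise choose $\lambda$ with $\|t-\lambda\|=d$. Then $|\lambda|\geq\frac12\|t\|$. Theorem~\ref{thm:lower}, applied to $\lambda^{-1}D$ and $X$, shows that $d>0$ and $\log(|\lambda|/d)\leq1+K/|\lambda|$. Hence
\[
 \|t\|\log(\|t\|/d)\leq(1+\log2)\|t\|+2K\leq6K.
\]
The second part follows by applying the first in the Calkin algebra and adding the inequality $\|T\|\leq2\gamma(T)$.
\end{proof}

\section{Commutators close to the identity}\label{sec:identity}
This section is devoted to Theorem~\ref{thm:identity}. We fix an even integer $n\geq2$ and set
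\[
 \eta=9\cdot3^{-n},\qquad\omega=e^{2\pi i/n}.
\]
Since $n(2/3)^n\leq1$, we have
\begin{equation}\label{eq:eta}
 n\eta\leq9\cdot2^{-n}.
\end{equation}

\begin{definition}
A chain of length $m\geq1$ and size $b$ from $G_0$ to $G_m$ consists of operators $G_0,\ldots,G_m$ of norm $\leq b$, acting on Hilbert spaces $\cH_0,\ldots,\cH_m$, and of invertible maps $A_k:\cH_k\to\cH_{k+1}$, $0\leq k<m$, such that
\[
 \|A_k^{\pm1}\|\leq3,\qquad\|G_{k+1}-A_kG_kA_k^{-1}\|\leq\eta,\qquad\|G_k-A_k^{-1}G_{k+1}A_k\|\leq\eta.
\]
\end{definition}

Chains can be reversed and concatenated, and we can take the direct sum of two chains of the same length. A constant sequence is a chain. Adding a scalar $c$ to all the $G_k$ gives a chain of size $b+|c|$. Finally, either end of a chain can be replaced by a unitarily equivalent operator without changing the length, by absorbing the unitary into $A_0$ or $A_{m-1}$.

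Let $(e_j)_{j\in\Z/n\Z}$ be the standard basis of $\C^n$. Given operators $w_0,\ldots,w_{n-1}$ on a Hilbert space $\cK$, we define an operator on $\C^n\otimes\cK$ by
\[
 S(w_0,\ldots,w_{n-1})(e_j\otimes\xi)=e_{j+1}\otimes w_j\xi.
\]
Its norm is $\max\|w_j\|$. Let $U$ be the cyclic shift $e_j\mapsto e_{j+1}$ of $\C^n$. It is unitary with eigenvalues $\omega^j$, and $S(V,\ldots,V)=U\otimes V$. We also need the nilpotent operator
\[
 Z=S(9,\ldots,9,0)\quad\text{on }\C^n\otimes\cH.
\]

\begin{lemma}\label{lem:circle}
Let $V$ be an invertible operator on an infinite-dimensional space $\cK$, with $\|V\|\leq3$ and $\|V^{-1}\|\leq1$. Then there is a chain of length $n$ and size $9$ from $U\otimes V$ to $Z$.
\end{lemma}
\begin{proof}
For $0\leq k\leq n-1$ set
\[
 G_k=S(\underbrace{9,\ldots,9}_{k},\underbrace{V,\ldots,V}_{n-1-k},9^{-k}V^{k+1}),
\]
and set $G_n=S(9,\ldots,9,0)$. Then $G_0=U\otimes V$, $G_n\cong Z$ and $\|G_k\|\leq9$.

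For $k\leq n-2$ let $A_k=a_0\oplus\cdots\oplus a_{n-1}$, where $a_j=\frac13$ for $j\leq k$ and $a_j=3V^{-1}$ for $j>k$. Then $\|A_k^{\pm1}\|\leq3$. Conjugation by $A_k$ replaces the weight $w_j$ by $a_{j+1}w_ja_j^{-1}$, with $a_n=a_0$. Applied to $G_k$, it turns $w_k=V$ into $9$, multiplies $w_{n-1}$ by $V/9$, and leaves the other weights unchanged. Thus $A_kG_kA_k^{-1}=G_{k+1}$.

For the last step we take $A_{n-1}=1$. This is allowed because
\[
 \|G_n-G_{n-1}\|=9^{1-n}\|V^n\|\leq9\cdot3^{-n}=\eta.\qedhere
\]
\end{proof}

\begin{remark}
This lemma is itself an instance of division by $x-y$. Let $V=v$ be a scalar with $1<|v|\leq3$, and pass from $vU$ to $U$ through $Z$. The product of all the similarities is $\operatorname{diag}(v^{-j})$. In the eigenbasis of $U$ its matrix is a constant multiple of $y/(y-x)$, where $x$ and $y$ run over the eigenvalues of $U$ and $vU$. It intertwines the two operators up to an error of rank one. That error is large at both ends of the chain, but exponentially small in the middle.
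\end{remark}

We now set $Q=(Z-2)\oplus Z$, so that $Q+2=Z\oplus(Z+2)$.

\begin{proposition}\label{prop:translation}
There is a chain of length $2n$ and size $11$ from $Q$ to $Q+2$.
\end{proposition}
\begin{proof}
Let $N=U\otimes1_\cH$ and $Y=U\otimes(N+2)$. Since $N$ is unitary, Lemma~\ref{lem:circle} applies to $V=N+2$, as well as to $V=1_\cH$. It gives chains of length $n$ and size $9$ from $Y$ to $Z$ and from $N$ to $Z$. Add $\pm2$ to the second chain and take the direct sum with the first. We obtain chains of length $n$ and size $11$
\begin{equation}\label{eq:twochains}
 \text{from }Y\oplus(N\pm2)\text{ to }Z\oplus(Z\pm2).
\end{equation}

The operator $Y$ is normal, and its spectrum consists of the eigenvalues $\omega^j(\omega^l+2)$, each of infinite multiplicity. For $j=0$ these are the eigenvalues of $N+2$. For $j=n/2$ they are the numbers $\omega^{l+n/2}-2$, that is, the eigenvalues of $N-2$. Consequently
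\begin{equation}\label{eq:swindle}
 Y\oplus(N-2)\cong Y\cong Y\oplus(N+2).
\end{equation}
We may therefore follow the chain~(\ref{eq:twochains}) with the minus sign backwards, and then the chain with the plus sign forwards.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
The lower bound follows from Theorem~\ref{thm:lower}. For the upper bound, let $(G_k,A_k)$ be the chain of Proposition~\ref{prop:translation}, and set
\begin{equation}\label{eq:Pk}
 P_k=nG_k-k+n.
\end{equation}
Then $\|P_k\|\leq12n$ for $0\leq k\leq2n$. Moreover $P_0=nQ+n=P_{2n}$, so the family $(P_k)$ can be indexed by $\Z/2n\Z$. We have
\begin{equation}\label{eq:Tk}
 T_{k+1}:=A_kP_kA_k^{-1}-P_{k+1}=1+n(A_kG_kA_k^{-1}-G_{k+1}).
\end{equation}
Hence $T=\bigoplus T_k$ satisfies $\|T-1\|\leq n\eta$, and Lemma~\ref{lem:division} gives $\gamma(T)\leq9\cdot12n$. We have shown that
\[
 \Gamma(\eps)\leq108\,n\qquad\text{whenever $n\geq2$ is even and }9n3^{-n}\leq\eps.
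\]
The least such $n$ is asymptotic to $\log\frac1\eps/\log3$ as $\eps\to0$, which proves the last assertion of the theorem. By~(\ref{eq:eta}) it never exceeds $\log_2(9/\eps)+2$, and $108(\log_2(9/\eps)+2)\leq156\log\frac1\eps+560$.
\end{proof}

Infinite-dimensionality entered the proof only through an isomorphism $\cH\oplus\cH\simeq\cH$. This gives the optimal form of the result of~\cite{KJ}.

\begin{corollary}
Theorem~\ref{thm:identity} holds in every non-zero unital $C^*$-algebra containing isometries $s_1,s_2$ with $s_1s_1^*+s_2s_2^*=1$. In particular, it holds in every properly infinite von Neumann algebra.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:lower}. The two isometries generate a copy of the simple algebra $\cO_2$ (see~\cite{Cu}), so it suffices to prove the upper bounds in $\cO_2$. Represent $\cO_2$ unitally on $\cH$. For all $a,b\geq1$ there is a unitary $\cH^a\to\cH^b$ with entries in $\cO_2$.

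In the proof of Proposition~\ref{prop:translation} all spaces are finite powers of $\cH$. All operators are scalar matrices, except for the unitaries implementing $G_n\cong Z$ and~(\ref{eq:swindle}). After $Y$ and $N$ have been diagonalized by scalar matrices, these unitaries only have to identify various spaces $\cH^a$ and $\cH^b$. So they can be chosen with entries in $\cO_2$. The two factors of the commutator then lie in a matrix algebra over $\cO_2$, which is isomorphic to $\cO_2$.
\end{proof}

\section{The commutator cost of compact operators}\label{sec:compact}
We turn to the upper bound in Theorem~\ref{thm:general}. The next lemma plays the role of a partition of unity subordinate to local charts. We call a family of non-zero finite-dimensional subspaces of $\cH$ \emph{large} if every finite-dimensional subspace of $\cH$ is orthogonal to some member of the family.

\begin{lemma}\label{lem:localization}
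Let $T$ be an operator on $\cH$, and let $\cL_1,\cL_2,\ldots$ be large families. Then there are mutually orthogonal subspaces $L_j\in\cL_j$ and a decomposition $\cH=\cH_0\oplus\cH_1$ such that, whenever $j\equiv i\bmod2$, the space $L_j$ is contained in $\cH_i$ and reduces $T_{\cH_i}$.
\end{lemma}
\begin{proof}
For a finite-dimensional subspace $L$ write $\tilde L=L+TL+T^*L$. Choose $L_j\in\cL_j$ inductively, orthogonal to $\tilde L_l+T\tilde L_l+T^*\tilde L_l$ for all $l<j$. Then the spaces $\tilde L_j$ are mutually orthogonal. Set
\[
 \cH_0=\bigoplus_{j\text{ even}}L_j\oplus\bigoplus_{j\text{ odd}}(\tilde L_j\ominus L_j),\qquad\cH_1=\cH_0^\perp.
\]
If $j\equiv i\bmod2$, then $L_j\subset\cH_i$ and $\tilde L_j\ominus L_j\perp\cH_i$. Hence the orthogonal projection onto $\cH_i$ maps $TL_j$ and $T^*L_j$ into $L_j$.
\end{proof}

Compact operators were shown to be commutators in~\cite{BHP}. We need this with a bound.

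\begin{proposition}\label{prop:compact}
If $T$ is a compact operator on $\cH$, then $\gamma(T)\leq8\|T\|$.
\end{proposition}
\begin{proof}
We may assume $T\neq0$. Let $\cL_j$ consist of the lines spanned by unit vectors $x$ with $|\acou{Tx}x|\leq2^{-j}\|T\|$. This family is large, since $\acou{Tx}x$ tends to $0$ along every orthonormal sequence. By Lemma~\ref{lem:localization}, each $T_{\cH_i}$ is the direct sum of an operator $W$ of norm $\leq\|T\|$ and of infinitely many scalars, whose absolute values add up to at most $\|T\|$.

Distribute these scalars into infinite families indexed by $\Z$, and adjoin $W$ to one of the families. We get $T_{\cH_i}\cong\bigoplus_{k\in\Z}T_k$, where each $T_k$ acts on $\cH$ and $\sum\|T_k\|\leq2\|T\|$. Equation~(\ref{eq:untwisted}) then has the solution $P_k=-\sum_{l\leq k}T_l$. Lemma~\ref{lem:division} with $A_k=1$ gives $\gamma(T_{\cH_i})\leq2\|T\|$, and Lemma~\ref{lem:blocks} concludes the proof.
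\end{proof}

\section{The commutator cost of non-compact operators}\label{sec:noncompact}
We keep the notation of Section~\ref{sec:identity}. The first step is to show that a chain can absorb an arbitrary direct summand.

\begin{lemma}\label{lem:absorption}
Let $B$ be an invertible operator on $\cH$ with $\|B\|\leq3$ and $\|B^{-1}\|\leq1$. Then there is a chain of length $2n$ and size $11$ from $Q$ to $Q\oplus B$.
\end{lemma}
\begin{proof}
Let $V=B\oplus B\oplus\cdots$. Since $U\otimes V\cong\bigoplus_j\omega^jV$ and $V\cong V\oplus B$, we have $U\otimes V\cong(U\otimes V)\oplus B$. Lemma~\ref{lem:circle} gives chains of length $n$ and size $9$ from $Z$ to $U\otimes V$ and from $(U\otimes V)\oplus B$ to $Z\oplus B$. Concatenate them and add the constant summand $Z-2$.
\end{proof}

\begin{proposition}\label{prop:partner}
Let $W$ be an operator on $\cH$ with $\|W-1\|\leq n$. Then there is an operator $E$ on $\cH$ such that
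\[
 \|E\|\leq9\cdot2^{-n}\qquad\text{and}\qquad\gamma\bigl(W\oplus(1+E)\bigr)\leq153\,n.
\]
\end{proposition}
\begin{proof}
Extend the chain of Proposition~\ref{prop:translation} to a two-sided sequence $(\tilde G_k)_{k\in\Z}$ by requiring $\tilde G_{k+2n}=\tilde G_k+2$ and repeating the maps $A_k$ periodically. Then $\tilde G_0=Q$, and the sequence $\tilde P_k=n\tilde G_k-k+n$ is periodic and bounded by $12n$.

The operator $B=2-n^{-1}(W-1)$ satisfies the assumptions of Lemma~\ref{lem:absorption}, and so does $2\cdot1_\cH$. Set $m=4n+1$ and define $(G_k)_{k\in\Z}$ as follows.\smallskip

- For $k\leq0$ let $G_k=\tilde G_k$, and for $k\geq m$ let $G_k=\tilde G_{k-m}$.\smallskip

- Let $G_0,\ldots,G_{2n}$ be a chain of size $11$ from $Q$ to $Q\oplus2\cdot1_\cH$.\smallskip

- Let $G_{2n+1},\ldots,G_m$ be a chain of size $11$ from $Q\oplus B$ to $Q$.\smallskip

\noindent For $k\neq2n$ let $A_k$ be the map supplied by the relevant chain, and set $A_{2n}=1$.

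Define $P_k$ and $T_k$ by~(\ref{eq:Pk}) and~(\ref{eq:Tk}). We have $P_k=\tilde P_k$ for $k\leq0$ and $P_k=\tilde P_{k-m}-m$ for $k\geq m$, while $\|P_k\|\leq14n+1$ for $0\leq k\leq m$. Thus $\|P_k\|\leq17n$ for all $k$. By~(\ref{eq:Tk}) and~(\ref{eq:eta}) we have $\|T_{k+1}-1\|\leq9\cdot2^{-n}$ for $k\neq2n$. At the remaining index we get
\[
 T_{2n+1}=1+n\bigl(0\oplus(2-B)\bigr)=1\oplus W.
\]
Therefore $\bigoplus T_k\cong W\oplus(1+E)$ with $\|E\|\leq9\cdot2^{-n}$. By Lemma~\ref{lem:division} its cost is at most $9\cdot17n$.
\end{proof}

This proposition gives no control on $E$ apart from its norm. The following model operators have enough room to supply whichever $E$ is needed.

\begin{proposition}\label{prop:model}
Let $d>0$ and $T=W\oplus R_0\oplus R_1\oplus\cdots$, where $W$ acts on $\cH$ and
\[
 R_k=1+\begin{pmatrix}p_k&q_k\\ r_k&s_k\end{pmatrix}
\]
acts on $\cH\oplus\cH$. Assume that $\|R_k-1\|\leq2d$ and that $r_k$ is invertible with $\|r_k^{-1}\|\leq10/d$. Let $n\geq2$ be an even integer such that
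\[
 \|W-1\|\leq n,\qquad62d\leq n,\qquad9\cdot2^{-n}\leq d.
\]
Then $\gamma(T)\leq C_0n$, where $C_0$ is an absolute constant.
\end{proposition}
\begin{proof}
We construct operators $W_k$ and $E_k$ on $\cH$ inductively, starting from $W_0=W$. Suppose that $\|W_k-1\|\leq n$. Let $E_k$ be the operator attached to $W_k$ by Proposition~\ref{prop:partner}, so that $\|E_k\|\leq d$. Set
\[
 F_k=(E_k-p_k)r_k^{-1},\qquad S_k=\begin{pmatrix}1&F_k\\0&1\end{pmatrix},\qquad W_{k+1}=1+s_k-r_kF_k.
\]
Then $\|F_k\|\leq30$ and $\|W_{k+1}-1\|\leq62d\leq n$, so the induction can continue. A direct computation gives
\[
 S_kR_kS_k^{-1}=\begin{pmatrix}1+E_k&*\\ *&W_{k+1}\end{pmatrix}.
\]

Let $S=1\oplus S_0\oplus S_1\oplus\cdots$ and $T'=STS^{-1}$. We have $\|S^{\pm1}\|\leq31$ and $\|T'\|\leq31^2(n+1)$. Let $\cM_k$ be the sum of the two copies of $\cH$ on which $W_k$ and $1+E_k$ act. The whole space is $\bigoplus_{k\geq0}\cM_k$, and the diagonal block of $T'$ on $\cM_k$ is $W_k\oplus(1+E_k)$. The other non-zero blocks of $T'$ only connect $\cM_k$ with $\cM_{k\pm1}$.

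It follows that the compressions of $T'$ to $\bigoplus_{k\text{ even}}\cM_k$ and to $\bigoplus_{k\text{ odd}}\cM_k$ are direct sums of operators of cost $\leq153n$. Lemmas~\ref{lem:formal} and~\ref{lem:blocks} now give
\[
 \gamma(T)\leq31^4\gamma(T')\leq31^4\bigl(459n+\tfrac32\,31^2(n+1)\bigr).\qedhere
\]
\end{proof}

It remains to find these models inside a general operator.

\begin{lemma}[cf.~\cite{BP}]\label{lem:pairs}
Let $T$ be an operator on $\cH$ with $\delta(T)>0$. For every finite-dimensional subspace $F$ there are orthonormal vectors $x,y\in F^\perp$ such that $|\acou{Tx}y|\geq\delta(T)/10$.
\end{lemma}
\begin{proof}
Suppose not, and set $t=\delta(T)/10$ and $T'=T_{F^\perp}$. Then $\|T'x-\acou{T'x}xx\|\leq t$ for every unit vector $x\in F^\perp$. If $x,y\in F^\perp$ are orthonormal, then so are $(x\pm y)/\sqrt2$. Hence $|\acou{T'(x+y)}{x-y}|\leq2t$, and expanding this gives
\[
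 |\acou{T'x}x-\acou{T'y}y|\leq4t.
\]
Fix a unit vector $x_0\in F^\perp$ and set $\mu=\acou{T'x_0}{x_0}$. For any unit vector $x\in F^\perp$ we may take $y$ orthogonal to both $x$ and $x_0$, which gives $|\acou{T'x}x-\mu|\leq8t$. Thus $\|T'-\mu\|\leq9t$. As $F$ is finite-dimensional we get $\|T-\mu\|_\ess\leq9t<\delta(T)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound is Corollary~\ref{cor:lower}. For the upper bound, Proposition~\ref{prop:compact} and the definition of $\Phi$ allow us to assume that $\delta=\delta(T)$ is positive.

The set of $\lambda\in\C$ with $\|T-\lambda\|_\ess<2\delta$ is open and non-empty, so it contains some $\lambda\neq0$. Note that $|\lambda|\leq3\|T\|_\ess$. Choose a finite-dimensional subspace $F_0$ such that the restriction of $T-\lambda$ to $F_0^\perp$ has norm $\leq2\delta$. Let $\cL$ be the family of planes spanned by orthonormal vectors $x,y\in F_0^\perp$ with $|\acou{Tx}y|\geq\delta/10$. It is large by Lemma~\ref{lem:pairs}.

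Apply Lemma~\ref{lem:localization} with $\cL_j=\cL$ for all $j$. Each $T_{\cH_i}$ then has infinitely many direct summands $T_{L_j}$. In the basis $(x,y)$ these are $2\times2$ matrices with $\|T_{L_j}-\lambda\|\leq2\delta$, whose lower left entry has modulus $\geq\delta/10$. Distribute them into infinitely many infinite families, and adjoin one family to the remaining part of $T_{\cH_i}$. This puts $\lambda^{-1}T_{\cH_i}$ in the form considered in Proposition~\ref{prop:model}, with
\[
 d=\delta/|\lambda|,\qquad\|W-1\|\leq4\|T\|/|\lambda|.
\]

Let $n$ be the least even integer such that
\[
 n\geq62\|T\|/|\lambda|\qquad\text{and}\qquad n\geq\log_2(27\|T\|_\ess/\delta).
\]
Then $\|W-1\|\leq n$ and $62d\leq n$, and $9\cdot2^{-n}\leq\delta/(3\|T\|_\ess)\leq d$. Proposition~\ref{prop:model} therefore gives $\gamma(T_{\cH_i})\leq C_0n|\lambda|$. On the other hand,
\[
 n|\lambda|\leq62\|T\|+3\|T\|_\ess\bigl(2+\log_2(27\|T\|_\ess/\delta)\bigr)\leq100\,\Phi(T).
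\]
By Lemma~\ref{lem:blocks} we conclude that $\gamma(T)\leq(300C_0+\frac32)\Phi(T)$.
\end{proof}

We end with two consequences. The first says that the logarithmic rate is attained in every admissible direction at the identity.

\begin{corollary}
1) Let $S$ be an operator on $\cH$ with $\delta(S)>0$. Then, for all small enough $\eps>0$, the ratio $\gamma(1+\eps S)/\log\frac1\eps$ lies between two positive absolute constants.\smallskip

2) For every non-scalar element $t$ of the Calkin algebra we have, up to absolute factors,
\[
 \gamma(t)\asymp\|t\|\Bigl(1+\log\frac{\|t\|}{\dist(t,\C)}\Bigr).
\]
\end{corollary}
\begin{proof}
Since $\delta(1+\eps S)=\eps\delta(S)$, we have $\Phi(1+\eps S)\sim\log\frac1\eps$ as $\eps\to0$. So the first part follows from Theorem~\ref{thm:general}. In the second part the lower bound follows from Corollary~\ref{cor:lower} and the inequality $\|t\|\leq2\gamma(t)$. For the upper bound, apply Theorem~\ref{thm:general} to a lift of $t$ of norm $\leq2\|t\|$.
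\end{proof}

\begin{thebibliography}{BHP}

\bibitem[AS]{AS} J.~H. Anderson and J.~G. Stampfli, \emph{Commutators and compressions}, Israel J. Math. \textbf{10} (1971), 433--441.

\bibitem[BHP]{BHP} A. Brown, P.~R. Halmos and C. Pearcy, \emph{Commutators of operators on Hilbert space}, Canad. J. Math. \textbf{17} (1965), 695--708.

\bibitem[BP]{BP} A. Brown and C. Pearcy, \emph{Structure of commutators of operators}, Ann. of Math. (2) \textbf{82} (1965), 112--127.

\bibitem[Cu]{Cu} J. Cuntz, \emph{Simple $C^*$-algebras generated by isometries}, Comm. Math. Phys. \textbf{57} (1977), 173--185.

\bibitem[Ha]{Ha} P.~R. Halmos, \emph{Commutators of operators, II}, Amer. J. Math. \textbf{76} (1954), 191--198.

\bibitem[He]{He} D.~A. Herrero, \emph{Normal limits of nilpotent operators}, Indiana Univ. Math. J. \textbf{23} (1974), 1097--1108.

\bibitem[JOS]{JOS} W.~B. Johnson, N. Ozawa and G. Schechtman, \emph{A quantitative version of the commutator theorem for zero trace matrices}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 19251--19255.

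\bibitem[KJ]{KJ} K.~M. Krishna and P.~S. Johnson, \emph{Commutators close to the identity in unital $C^*$-algebras}, Proc. Indian Acad. Sci. Math. Sci. \textbf{132} (2022). See also \S6.5 of arXiv:2202.13697.

\bibitem[Pon]{Po} R. Ponge, \emph{Traces on pseudodifferential operators and sums of commutators}, J. Anal. Math. \textbf{110} (2010), 1--30; arXiv:0707.4265.

\bibitem[Pop]{Pop} S. Popa, \emph{On commutators in properly infinite $W^*$-algebras}, in: Invariant subspaces and other topics, Oper. Theory Adv. Appl. \textbf{6}, Birkh\"auser, 1982, 195--207.

\bibitem[Ro]{Ro} M. Rosenblum, \emph{On the operator equation $BX-XA=Q$}, Duke Math. J. \textbf{23} (1956), 263--269.

\bibitem[Ta]{Ta} T. Tao, \emph{Commutators close to the identity}, J. Operator Theory \textbf{82} (2019), 369--382; arXiv:1805.11131.

\bibitem[TW]{TW} A. Thom and J. Wang, \emph{Commutators in continuous regular rings}, arXiv:2609.23510.

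\bibitem[TE]{TE} L.~N. Trefethen and M. Embree, \emph{Spectra and pseudospectra}, Princeton University Press, 2005.

\bibitem[Wa]{Wa} J. Wang, \emph{A uniform commutator bound in finite von Neumann algebras}, arXiv:2609.16932.

\bibitem[Wie]{Wie} H. Wielandt, \emph{\"Uber die Unbeschr\"anktheit der Operatoren der Quantenmechanik}, Math. Ann. \textbf{121} (1949), 21.

\bibitem[Win]{Wi} A. Wintner, \emph{The unboundedness of quantum-mechanical matrices}, Phys. Rev. \textbf{71} (1947), 738--739.

\end{thebibliography}

\end{document}
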